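\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbf{Z}}\def\Q{\mathbf{Q}}\def\C{\mathbf{C}}\def\R{\mathbf{R}}
\def\T{\mathbf{T}}\def\HH{\mathbf{H}}\def\D{\mathbf{D}}\def\e{\mathbf{e}}
\def\OL{\mathcal{O}}\def\B{\mathcal{B}}\def\G{\mathcal{G}}
\def\I{\mathcal{I}}\def\J{\mathcal{J}}\def\Y{\mathcal{Y}}
\def\g{\mathfrak{g}}\def\dd{\mathfrak{d}}\def\M{\mathfrak{M}}
\def\GL{\mathrm{GL}}\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}\def\SL{\mathrm{SL}}
\def\asp{\mathrm{asp}}\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}
\def\Frob{\mathrm{Frob}}\def\sph{\mathrm{sph}}\def\pr{\mathrm{pr}}
\def\cris{\mathrm{cris}}\def\st{\mathrm{st}}\def\dR{\mathrm{dR}}
\def\Fil{\mathrm{Fil}}\def\diag{\mathrm{diag}}\def\eps{\epsilon}
\def\Qbar{\overline{\Q}}
\DeclareMathOperator{\tr}{tr}

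\begin{document}
\title{Adjoint Selmer groups of abelian surfaces at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a polarized abelian surface over a totally real field $F$ of degree $d$. For a prime $p$, let $r=r_p$ be the representation of $G_F$ on $H^1(A_{\overline F},\Z_p)$. Let $\asp^0(r)$ be the lattice of rank $10$ formed by the endomorphisms which are skew for the Weil pairing. These lattices come from a motive of weight zero. If one grants the conjectures of Bloch and Kato~\cite{BK}, then
$$\bigoplus_p H^1_f(F,\asp^0(r_p)\otimes\Q_p/\Z_p)$$
is a finite group, whose order enters the formula for the adjoint $L$-value at $s=1$. So every summand should be finite and almost all should vanish, whatever the reduction of $A$ at $p$.

For motives with distinct Hodge--Tate weights, unconditional results in this direction begin with Flach~\cite{Flach} and Wiles~\cite{W}. Finiteness is now known with no hypothesis on the residual representation, by work of Newton--Thorne~\cite{NT} and A'Campo--Hevesi--Thorne--Whitmore~\cite{AHTW}. Abelian surfaces have repeated weights and lie outside these theorems. Calegari, Geraghty and Harris~\cite{CGH} treated semistable modular surfaces over $\Q$ with $\End(A)=\Z$. They proved vanishing at those large ordinary primes where the unit roots satisfy
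$$(\alpha^2-1)(\beta^2-1)(\alpha-\beta)(\alpha^2\beta^2-1)\not\equiv0 \pmod p,$$
which form a set of density one. The lifting theorems of~\cite{BCGP,BCGP2} also concern ordinary primes and depend on the residual representation. The introduction of~\cite{AHTW} asks for a result on abelian surfaces without residual hypotheses. Our main theorem establishes the finiteness of the whole direct sum.

\begin{theorem}\label{main}
Let $A$ be an abelian surface over a totally real field $F$ with $\End(A_{\overline F})=\Z$. Then the group $H^1_f(F,\asp^0(r_p)\otimes\Q_p/\Z_p)$ is
\begin{enumerate}
\item finite for every prime $p$, and
\item zero for all but finitely many $p$.
\end{enumerate}
\end{theorem}

Part (1) includes $p=2$, primes of bad or supersingular reduction, and primes where $A[p]$ is reducible. All endomorphisms of a semistable surface over $\Q$ are defined over $\Q$, so part (2) contains the theorem of~\cite{CGH}.

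Following~\cite{NT}, call a subgroup of $\GL_4(\Qbar_p)$ \emph{enormous} if the algebras $\Qbar_p[h]$, for $h$ in the subgroup with distinct eigenvalues, span $M_4(\Qbar_p)$. The next result is the analogue for $\asp^0(r)$ of the main theorem of~\cite{AHTW}.

\begin{theorem}\label{second}
Let $A$ be a modular abelian surface over a totally real field $F$, and let $p$ be any prime such that $r_p(G_{F(\zeta_{p^\infty})})$ is enormous. Then $H^1_f(F,\asp^0(r_p)\otimes\Q_p)=0$.
\end{theorem}

Like~\cite{BCGP}, both theorems use Arthur's classification for $\GSp_4$~\cite{GT}. Our method does not reach surfaces for which $r_p\otimes\Qbar_p$ is reducible, such as products of elliptic curves.

We bound the dual Selmer group by constructing classes ramified at auxiliary primes, as in~\cite{W,Kgeo,KP}. The weight two form attached to $A$ occurs once in coherent $H^0$ and $d$ times in $H^1$. Given $d+1$ Taylor--Wiles primes, it therefore deforms to first order along some combination of their diamond operators. This count is a first-order version of the Calegari--Geraghty method~\cite{CG}, and the obstructions are derived Hecke operators as in~\cite{HV}. We work with ultraproducts and invert a discriminant, following~\cite{Pan,NT,AHTW}.

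The main difficulty is to show that the resulting Galois deformation is de Rham. We place it in a finite slope family and interpolate one crystalline period for each $p$-stabilization. For eigenforms in characteristic zero this idea is due to Kisin, Jorza and Mok~\cite{Koc,Jorza,Mok}. It is related to the doubling argument of~\cite{CG}, and finite slope families were combined with patching in~\cite{BHS}. To apply it to our torsion forms, we need estimates which are uniform in the auxiliary level. These come from Theorem~\ref{traces}: a cusp form of large weight is a trace, with bounded denominator, from every deeper tame level. We deduce this from Andr\'e's direct summand theorem. Traces from arbitrary finite covers play a similar role in birational geometry~\cite{BMP}.

\section{Relation with special values}

Let $E/\Q_p$ be a sufficiently large finite extension, with integers $\OL$ and uniformizer $\varpi$. Put $\g=\asp^0(r)\otimes\OL$ and $\g_E=\g[1/p]$. The Hodge numbers of $\g_E$ are $(3,4,3)$, and each complex conjugation fixes a subspace of dimension $4$. The Greenberg--Wiles formula therefore gives
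\begin{equation}\label{GW}
\dim H^1_f(F,\g_E(1))=d+\dim H^1_f(F,\g_E).
\end{equation}
Thus Theorem~\ref{main} implies that $\dim H^1_f(F,\mathrm{Sym}^2V_pA)=d$ for every $p$. The adjoint Gamma factor at a real place is $\Gamma_\C(s+1)^3\Gamma_\R(s)\Gamma_\R(s+1)^3$, so $d$ is also the expected order of vanishing of the adjoint $L$-function at $s=0$. A formula for the order of the Selmer group would involve the regulator of $d$ motivic classes. We construct no such classes and prove no such formula.

\section{Uniform estimates}

Fix $\Qbar_p\simeq\C$. Let $G=\mathrm{PGSp}_4/F$, and write $G_p\times G^p$ for its finite adelic points. For a neat level $K=K_pK^p$ with $K_p\subset G(\OL_F\otimes\Z_p)$, let $Y_K$ be the Hilbert--Siegel variety over $E$ and $X_K$ its minimal compactification. The latter is normal of dimension $3d$, with boundary of codimension $2d\ge2$. Let $\J$ be the ideal of the reduced boundary. Let $\omega$ be the ample bundle with automorphy factor $\prod_{v|\infty}\det(C_vZ_v+D_v)/\nu_v$, where $\nu$ is the similitude. All weights of modular forms will be even.

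If $\Omega$ is $X=X_K$ or an affinoid open in it, and $K'\subset K$, let $S_k(\Omega,K')$ be the space of sections of $\J\omega^k$ on the preimage of $\Omega$ in $X_{K'}$.

Each component of $Y_K$ has a finite \'etale cover by a moduli space of polarized abelian varieties of dimension $2d$ with $F$-action. The Pl\"ucker coordinates of the Hodge--Tate filtration, normalized by the multiplier of the level structure, give sections $z_0,z_1,\ldots$ of $\omega\otimes\C_p$ on $\Y=\varprojlim Y_K(\Qbar_p)$. They have no common zero and are $G^p$-invariant. Under $G_p$ they transform as the standard basis of
$$\textstyle\bigwedge^{2d}_{\Z_p}(\OL_F\otimes\Z_p)^4\otimes (N_{F/\Q}\circ\nu)^{-1}.$$
We let $z_0$ correspond to the span of the last two coordinates. Give $\omega$ the norm for which $\max_j\|z_j\|=1$ at each point. For small $K_p$ there are modular forms $\tilde z_j$ of some weight $l\ge2$ with
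\begin{equation}\label{approx}
\|\tilde z_j-z_j^l\|\le|p|^3.
\end{equation}
For Siegel varieties this follows from Scholze's formal models~\cite[proof of Theorem~4.3.1]{Sch}, on which $\omega$ is ample and the $z_j$ are defined modulo $p^3$: one lifts a large power. In our case, pull back to the moduli cover and take the norm down to $Y_K$.

By \eqref{approx}, our norm extends to $X_K$ and is equivalent to the norm defined by any integral model. We use supremum norms on sections. The group $G^p$ acts isometrically, and each element of $G_p$ acts boundedly. From now on, $K'$ denotes an open normal subgroup of $K$ with $K'_p=K_p$. \emph{Constants $C$ never depend on $K'$.}

\subsection{Traces}

\begin{theorem}\label{traces}
There is a $k_0$ with the following property. For each $k\ge k_0$ there is a $C$ such that, for all $K'$, every $f\in S_k(X,K)$ is the trace of some $f'\in S_k(X,K')$ with $\|f'\|\le C\|f\|$.
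\end{theorem}

\begin{proof}
Let $\I(K)$ be the space of cusp forms which are traces, from every $K'$, of cusp forms of bounded norm. If $K'\subset K''\subset K$, a trace from $K'$ to $K$ is also a trace from $K'$ to $K''$ with the same bound: sum first over $K''\backslash K$. Hence $\I=\bigcup\I(K')$ is a $G^p$-stable graded ideal in the ring of modular forms of level $K_p$, and $\I^K=\I(K)$.

We first find a nonzero element of $\I(K)$ supported on a given component $Z$ of $X_K$. Choose a finite surjection $Z\to\mathbf P=\mathbf P^{3d}$ defined by modular forms. Let $Z'$ be a component of $X_{K'}$ over $Z$, and let $\mathcal Z'$ be the normalization of $\mathbf P_\OL$ in $Z'$. Every finite extension of a regular ring splits as a map of modules~\cite{Andre}. Applying this to homogeneous coordinate rings gives a retraction of $\OL_{\mathbf P}\to\OL_{\mathcal Z'}$. So there is a rational function $\beta$ with $\mathrm{Tr}_{Z'/\mathbf P}\beta=1$ which lies in the inverse different at every prime divisor of $\mathcal Z'$.

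This different is bounded independently of $K'$. At horizontal divisors it is the different of $Z/\mathbf P$, because $Z'\to Z$ is \'etale off the boundary. The vertical divisors lie over finitely many discrete valuations of $E(Z)$. After one fixed finite extension of $E(Z)$, the generic point lifts to the moduli space and its abelian variety is semistable at these valuations. Prime-to-$p$ level structures are then tamely ramified, and contribute at most a factor $p$ to the different.

We may therefore fix a nonzero cusp form $g$ on $Z$, divisible enough that $g\beta$ is a cusp form of norm at most $C$ for all $K'$. The set of traces $f$ of cusp forms of level $K'$ and norm at most $C$, such that $f$ is supported on $Z$ and $\mathrm{Tr}_{Z/\mathbf P}(f/g)=1$, is compact and nonempty. These sets decrease with $K'$, so they have a common element. Doing this for each $Z$, we obtain $h\in\I(K)$, of some weight $k_1$, which is nonzero on every component.

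Now extend scalars to $\C$, and let $k\ge k_1+6$. Suppose that $f\in S_k(X,K)$ is orthogonal to $\I(K)$, and hence to $\I$, for the Petersson product. We must show that $f=0$. Uniformize a component by the bounded domain $\mathcal D$, centred at an arbitrary point. Put $\Delta(z)=\prod_v\det(1-z_v\bar z_v)$, so that $\Delta^{-3}dz$ is the invariant measure.

For $\gamma\in G(F)^+$ lying in a suitable open subgroup of $G_p$, the function $h|\gamma$ is the restriction of a $G^p$-translate of $h$. Multiply it by the Poincar\'e series of the constant function $1$, in weight $k-k_1$ and at the level of $h|\gamma$. The product lies in $\I$, and unfolding gives
$$\int_{\mathcal D}f\cdot\overline{h|\gamma}\cdot\Delta^{k-3}\,dz=0.$$
The integrand is bounded uniformly in $\gamma$. By weak approximation, the identity holds for all $\gamma\in G(F\otimes\R)^+$. Choose $\gamma$ with $(h|\gamma)(0)\ne0$. Averaging over the rotations $z\mapsto e^{i\theta}z$ replaces $h|\gamma$ by its constant term. Thus $\int f\Delta^{k-3}dz=0$, that is, $f(0)=0$. The centre was arbitrary, so $f=0$.
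\end{proof}

\begin{lemma}\label{descent}
Let $\Omega$ be affinoid and $k$ arbitrary, or let $\Omega=X$ and $k\ge k_0$.
\begin{enumerate}
\item Every $f\in S_k(\Omega,K)$ is the trace of some $f'\in S_k(\Omega,K')$ with $\|f'\|\le C\|f\|$.
\item Let $g\in S_k(\Omega,K')$ and $\delta=\max_{\gamma\in K}\|\gamma g-g\|$. Then $\|g-f\|\le C\delta$ for some $f\in S_k(\Omega,K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Omega$ is affinoid. Maps of finite modules over an affinoid algebra are strict. Choose $k'\ge k_0$ and global generators $h_1,h_2,\ldots$ of $\J\omega^{k'}$, with $h_1$ nonzero on every component. By Theorem~\ref{traces}, $h_i=\tr h_i'$ with $\|h'_i\|\le C$. For (1), write $f=\sum f_ih_i$ with $\|f_i\|\le C\|f\|$, and take $f'=\sum f_ih_i'$.

For (2), put $g_i=\tr(gh'_i)$. Then $\|g_i-gh_i\|\le C\delta$, and so $\|g_ih_j-g_jh_i\|\le C\delta$. By normality, a tuple for which these differences vanish has the form $(fh_i)$, with $f$ a section of $\omega^k$. By strictness there is a section $f$ on $\Omega$ with $\|fh_i-g_i\|\le C\delta$. Hence $\|(f-g)h_1\|\le C\delta$.

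Cover $\Omega$ by finitely many affinoids trivializing $\omega^2$. Supremum norms at level $K'$ are attained above their finitely many Shilov points, where $h_1$ does not vanish. So $\|f-g\|\le C\delta$. In particular $f$ has norm at most $C\delta$ on the reduced boundary, and by strictness we may correct it to a cusp form.

For $\Omega=X$, part (1) is Theorem~\ref{traces}. Part (2) follows from the affinoid case, since the \v Cech differentials of a finite affinoid cover of $X_K$ have closed image.
\end{proof}

\subsection{Overconvergent forms}\label{oc}

Let $K_p$ now be the subgroup of the Iwahori subgroup whose lower left $2\times2$ block is divisible by $p$. For $v|p$, let $\eta_v=\diag(\varpi_v,\varpi_v,1,1)$. Define
$$V=\{\|z_j\|^l\le|p|\text{ for }j\neq0\},\qquad V'=\{\|z_j\|^l\le|p|^2\text{ for }j\ne0\}.$$
The transformation law of the $z_j$ shows that both sets are preserved by $K_p$, $G^p$ and the $\eta_v$, and that $\diag(p,p,1,1)$ carries $V$ into $V'$. They are also cut out by $|\tilde z_j/\tilde z_0|\le|p|$ and $|\tilde z_j/\tilde z_0|\le|p|^2$, so they define affinoids in $X_K$. In weight $k$ put
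$$u_v=q_v^{k-3}[K_p\eta_vK_p],\qquad u=\prod_{v|p}u_v^{e_v},$$
where $q_v$ is the norm and $e_v$ the ramification index of $v$. Then $u$ maps $S_k(V',K')$ to $S_k(V,K')$, with norm bounded independently of $k$. On classical forms, the image of $u$ is Iwahori-invariant.

\begin{lemma}\label{truncate}
The restriction $S_k(V,K)\to S_k(V',K)$ is compact. For each $f\in S_k(V,K)$ there is an $f_1\in S_k(X,K)$ with $\|f-f_1\|_{V'}\le C|p|^{k/l}\|f\|_V$, where $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
We may work at the level of the $\tilde z_j$ and then average. The graded module of cusp forms has finitely many generators $g_i$, of weights $k_i$, over $E[\tilde z_j]$. Put $w_j=\tilde z_j/p\tilde z_0$ for $j\neq0$. By strictness,
$$f=\sum_{k_i\equiv k\ (l)}\ \sum_{J}c_{i,J}\,w^J\,\tilde z_0^{(k-k_i)/l}g_i,\qquad |c_{i,J}|\le C\|f\|_V.$$
Multiplication by $\tilde z_0$ is an isometry on $V$, so $C$ depends only on $k$ modulo $l$. On $V'$ we have $|w^J|\le|p|^{|J|}$. The terms with $|J|\le(k-k_i)/l$ are global cusp forms. Both claims follow.
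\end{proof}

We vary the weight by Coleman's method~\cite{Col,MT}. Let $h$ be a sufficiently divisible power of the norm of $\tilde z_0$ to level $K$, and let $b$ be its weight. We can arrange that $|h/z_0^b-1|\le|p|^3$ on $V$, and that $x^b\equiv1\bmod p^3$ for all $x\in\Z_p^\times$. The functions
$$j(g)=gh/h\quad(g\in K_pG^p),\qquad j(\eta_v)=q_v^b\,\eta_vh/h$$
then satisfy $|j-1|\le|p|^3$ on $V$. Twisting each $g$ by the cocycle $j(g)^s$ defines Hecke operators on $S_2(V,K')\widehat\otimes E\langle s\rangle$. They are power series in $s$ whose coefficients tend to zero uniformly in $K'$ and in $g\in G^p$. At an integer $s$, the isometry $f\mapsto fh^s$ identifies them with the Hecke operators in weight $k=2+bs$.

\section{First-order deformations}

Throughout this section $A$ is modular, $r\otimes E$ is absolutely irreducible, and $A$ has semistable reduction with split toric part at each $v|p$. Frobenius elements are geometric, and the cyclotomic character $\chi$ has Hodge--Tate weight $-1$.

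Modularity means that there is a cuspidal representation $\pi$ of $G$, holomorphic of parallel weight $2$ and with cuspidal transfer to $\GL_4$, whose parameter at each finite place, twisted by $|\cdot|^{-1/2}$, is the Weil--Deligne representation of $H^1(A)$. All members of its packet are automorphic with multiplicity one~\cite{GT}, so we take $\pi_v$ generic for every finite $v$. Fix a neat level $K^\circ$, independent of $p$, at which $\pi$ has invariants. Let $S$ consist of the places above $p$ and those where $K^\circ$ is not hyperspecial. Our levels $K$ will be hyperspecial outside $S$. We use three known facts.

\begin{enumerate}
\item[(A1)] In $\varinjlim_{K_S}H^j(X_K,\J\omega^2)$, let $H^j_\pi$ be the generalized eigenspace for the Hecke eigenvalues of $\pi$ outside $S$. For $j=0,1$, it is a true eigenspace and a semisimple $G(F_S)$-module. The multiplicity of $\pi_S$ is one for $j=0$ and at most $d$ for $j=1$.
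\item[(A2)] If $\pi'$ is cuspidal and holomorphic of weight $k\ge4$, there is a representation $\rho_{\pi'}:G_F\to\GSp_4(\Qbar_p)$ with multiplier $\chi^{-1}$, de Rham with weights $2-k,0,1,k-1$. At every finite place it matches the twisted parameter of $\pi'$ up to semisimplification (\cite{Mok}, \cite[\S2.7]{BCGP}).
\item[(A3)] The Weil--Deligne representations of $A$ are pure~\cite[\S2.8]{BCGP}. Hence $H^1_f(F_v,\g_E)$ equals $H^1(F_v,\g_E)$ for $v\nmid p$, and equals $H^1_g(F_v,\g_E)$ for $v|p$.
\end{enumerate}

To see (A1), note that these groups inject into the cuspidal cohomology of a toroidal compactification, bijectively for $j=0$. The Serre dual of the latter is the $(\mathfrak p,K_\infty)$-cohomology of the space of automorphic forms~\cite{Su}. By strong multiplicity one for isobaric representations of $\GL_4$, only the packet of $\pi$ contributes. At each real place this packet has two members, contributing a line in degrees $0$ and $1$ respectively~\cite[\S3.10]{BCGP}. The K\"unneth formula gives the multiplicities.

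A \emph{Taylor--Wiles pair} $(\sigma,\alpha)$ consists of an element $\sigma\in G_{F(\zeta_{p^\infty})}$ such that $r(\sigma)$ has distinct eigenvalues $\alpha^{\pm1},\beta^{\pm1}\in E$, together with the choice of $\alpha$. It determines the element $\xi\in\g_E$ acting by $\pm1$ on the $\alpha^{\pm1}$-eigenspaces and by $0$ on the other two.

Fix $d+1$ pairs $(\sigma_i,\alpha_i)$. By Chebotarev, choose sets $Q_n=\{w_{i,n}\}$ of $d+1$ places outside $S$, of norm $1$ modulo $p^n$, with Frobenius lifts $\phi_{i,n}$ tending to $\sigma_i$ in $G_{F,S}$. Let $\tau_{i,n}$ lift a generator of tame inertia at $w_{i,n}$. Put $\Gamma_n=G_{F,S\cup Q_n}$ and $\G=\prod_n\Gamma_n$. This group contains $\phi_i=(\phi_{i,n})$ and $\tau_i=(\tau_{i,n})$, and receives $G_{F_v}$ diagonally.

Fix a nonprincipal ultrafilter, to which ``$\lim$'' and ``almost all $n$'' refer. Taking limits extends $r$ and $\chi$ to $\G$. Call a function on $\G$ \emph{approximable} if it has the form $\gamma\mapsto\lim f_n(\gamma_n)$, where the $f_n$ are locally constant with values in a fixed compact set. An identity which holds on all of $\G$ then holds for $f_n$ modulo $p^m$, for each $m$ and almost all $n$; otherwise a sequence of counterexamples would violate it. An approximable representation is continuous on $G_{F_v}$, because this group has only finitely many continuous homomorphisms to a given finite group.

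\begin{theorem}\label{classes}
There are a vector $a\in\OL^{d+1}$, nonzero modulo $\varpi$, and an approximable cocycle $c:\G\to\g_E$ with the following properties.
\begin{enumerate}
\item $c(\tau_i)=a_i\xi_i$ for all $i$.
\item $c|_{G_{F_v}}\in H^1_f(F_v,\g_E)$ for all $v\in S$.
\item Suppose that $p$ exceeds a constant depending only on $A/F$, that $\bar r$ is absolutely irreducible, and that each $\bar r(\sigma_i)$ has distinct eigenvalues. Then $c$ takes values in $\g$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Deforming the eigenform}

Let $x_1=\diag(*,*,1,1)$ and $x_2=\diag(*,1,*,1)$. These cocharacters form a basis, and $x_1^{\pm1},x_2^{\pm1}$ are the weights of the standard representation of the dual group $\Sp_4$.

Let $K_0(n)\supset K_1(n)$ be obtained from $K$ by imposing Iwahori and pro-unipotent Iwahori level at $Q_n$. Class field theory attaches to $\tau_{i,n}$ a generator $\zeta_{i,n}$ of the units of the residue field. Given $a\in\OL^{d+1}$, let $a^{(n)}:K_0(n)/K_1(n)\to\OL/p^n$ be the homomorphism sending $x_1(\zeta_{i,n})$ to $a_i$ and $x_2(\zeta_{i,n})$ to $0$. We lift its values arbitrarily to $\OL$.

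Let $(\Omega,k)$ be as in Lemma~\ref{descent}, with $\Omega$ \emph{stable}, meaning that its preimage in $\Y$ is $G^p$-stable. Let $\B=\B(\Omega)$ be the Banach space of bounded sequences $f_n\in S_k(\Omega,K_1(n))$, modulo those with $\lim\|f_n\|=0$. Define closed subspaces
\begin{align*}
\B_\sph&=\{f: f_n\text{ may be taken of level }K\},\\
\B_0&=\{f:\lim\max_{\delta\in K_0(n)}\|\delta f_n-f_n\|=0\},\\
\B_1&=\{f+\eps g: f\in\B_0,\ \lim\max_{\delta\in K_0(n)}\|\delta g_n-g_n-a^{(n)}(\delta)f_n\|=0\}\subset\B[\eps],
\end{align*}
where $\eps^2=0$. The projection $\pr:\B_1\to\B_0$ has kernel $\eps\B_0$.

The Bernstein operators at $w_{i,n}$, for the uniformizers attached to $\phi_{i,n}$, give an action of $R=E[x_{i,1}^{\pm1},x_{i,2}^{\pm1}:1\le i\le d+1]$ on $\B$, $\B_0$ and $\B_1$. Here we take square roots of the norms of the $w_{i,n}$ tending to $1$. Let $\HH$ be the commutative algebra generated by $R$ and by all sequences $(T_n)$ of $\OL$-integral spherical Hecke operators outside $S\cup Q_n$. Define $\lambda:\HH\to E$ by sending $(T_n)$ to the limit of its eigenvalues on $\pi$, and $(x_{i,1},x_{i,2})$ to $(\alpha_i,\beta_i)$.

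Let $W$ be the product of $d+1$ copies of the Weyl group, and put $\e=\sum_{w\in W}w$. The extension $R/R^W$ is Galois away from the product of the discriminants of the polynomials with roots $x_{i,1}^{\pm1},x_{i,2}^{\pm1}$. So some power $\dd\in R^W$ of this product satisfies
\begin{equation}\label{old}
\dd=\sum_jR_j\,\e\,R_j'\quad\text{in }R\rtimes W,\qquad R_j,R_j'\in R.
\end{equation}
Note that $\lambda(\dd)\ne0$.

\begin{lemma}\label{exact}
We have $\B_0[1/\dd]=R[1/\dd]\otimes_{R^W}\B_\sph$. The map $\pr$ has a continuous linear section $\iota$ over $\B_\sph$. The sequence $0\to\B_0\to\B_1\to\B_0\to0$ is exact after inverting $\dd$.
\end{lemma}

\begin{proof}
The Iwahori--Hecke algebras at $Q_n$ act on $\B_0$. Indeed, coset sums are well defined up to an error tending to zero, and averaging over the $Q_n$-component of $K_1(n)$ does not increase norms. Modulo $p^n$ these algebras are the group rings of the extended affine Weyl groups. Thus $R\rtimes W$ acts on $\B_0$, and $\e$ is the trace to level $K$. By Lemma~\ref{descent}(2), $\B_0^W=\e\B_0=\B_\sph$. Galois descent gives the first claim.

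Let $f\in\B_\sph$. By Lemma~\ref{descent}(1), we can write $f_n=\sum_\delta\delta f_n'$, where $\delta$ runs over $K_0(n)/K_1(n)$ and $\|f_n'\|\le C\|f_n\|$. Put $g_n=-\sum_\delta a^{(n)}(\delta)\,\delta f_n'$. Then $f+\eps g\in\B_1$. Surjections of Banach spaces over $E$ split, which gives $\iota$. The last claim follows from \eqref{old}.
\end{proof}

Take $k=2$. For small $K_p$, the stable affinoids $\{\|z_j\|=1\}$ cover $X_K$. Form the \v Cech cohomology $\check H^j$ of any finite cover by stable affinoids. The complex of $\B_\sph$ is the ultrapower of a strict complex with finite-dimensional cohomology, and $E$ is locally compact. Hence
$$\check H^j(\B_0)[1/\dd]=R[1/\dd]\otimes_{R^W}H^j(X_K,\J\omega^2).$$
By Lemma~\ref{exact}, $\check H^j(\B_1)[1/\dd]$ is also finite-dimensional and independent of the cover. Intersections and $G_p$-translates of stable affinoids are stable, so $G(F_S)$ acts on the direct limits over $K_S$.

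\begin{lemma}\label{eigen}
For some $a$ which is nonzero modulo $\varpi$, there is a homomorphism $\lambda_\eps=\lambda+\eps\lambda':\HH\to E[\eps]$ such that every vector of $\pi_S\subset H^0_\pi$ lifts to a $\lambda_\eps$-eigenvector in $\varinjlim\check H^0(\B_1)[1/\dd]$.
\end{lemma}

\begin{proof}
The extension $R/R^W$ is \'etale at $\lambda$. Taking generalized $\lambda$-eigenspaces therefore gives a $G(F_S)$-equivariant exact sequence
$$0\to H^0_\pi\xrightarrow{\ \eps\ }\widetilde H\to H^0_\pi\xrightarrow{\ \partial_a\ }H^1_\pi.$$
If $f+\eps g$ and $f+\eps g'$ are lifts of $f$ for $a$ and $a'$, then $f+\eps(xg+g')$ is a lift for $xa+a'$. So $\partial_a$ is $\OL$-linear in $a$. By (A1), $\Hom_{G(F_S)}(\pi_S,H^1_\pi)$ has dimension at most $d$. Hence $\partial_a$ kills $\pi_S$ for some primitive $a$.

For $T\in\HH$, the operator $T-\lambda(T)$ on the preimage of $\pi_S$ induces an equivariant map $\pi_S\to H^0_\pi$. By multiplicity one, this map is a scalar $\lambda'(T)$.
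\end{proof}

We fix this $a$ from now on.

\subsection{A finite slope family}

Take $K_p$ as in \S\ref{oc}, and $K^p$ so small that $K$ is neat and $\pi_S^{K_S}\neq0$. The twisted operators of \S\ref{oc} give commuting actions of $\HH$ and the $u_v$ on $\B_i\langle s\rangle=\B_i(V)\widehat\otimes E\langle s\rangle$. Identities between them may be checked at integers $s$.

We claim that $\Psi=\dd^3u^2$ is compact on $\B_1\langle s\rangle$. The ultrapower of a compact map is compact, so $u$ is compact on $\B_\sph\langle s\rangle$ by Lemma~\ref{truncate}. By \eqref{old}, $\Phi=\dd u$ is compact on $\B_0\langle s\rangle$. Put $\iota'=\sum R_j\iota\e R'_j$, so that $\pr\circ\iota'=\dd$. Then
$$\Psi=\Phi\,\iota'\,\Phi\,\pr+\Phi\,(\dd-\iota'\pr)\,\Phi.$$
Since $\dd-\iota'\pr$ has image in $\eps\B_0\langle s\rangle$, both terms factor through $\Phi$ on $\B_0\langle s\rangle$. This proves the claim.

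Choose $\mu$ larger than the valuations of the nonzero eigenvalues of $\lambda(\dd)^3u^2$ on $\pi_S^{K_S}$. By Riesz theory~\cite{Col}, over a small disc $\mathrm{Sp}\,\Lambda$ about $s=0$, the slope $\le\mu$ part for $\Psi$ is a finite free direct summand, compatible with specialization. After shrinking the disc, it has a Hecke-stable summand $N$ whose fibre $N_0$ is its generalized $\lambda$-eigenspace. Let $\T\subset\End_\Lambda(N)$ be generated over $\Lambda[\eps]$ by $\HH$ and the $u_v$. The $u_v$ are units in $\T$.

Call $s$ \emph{classical} if it is a sufficiently large positive integer in the disc. An element of $\T$ which kills $N_s$ for all classical $s$ is zero.

\begin{lemma}\label{classical}
For classical $s$ and $k=2+bs$, restriction $\B_1(X)\to\B_1(V)$ is an isomorphism on slope $\le\mu$ parts.
\end{lemma}

\begin{proof}
We have $\B_\sph(X)=S_k(X,K)$. By \eqref{old}, $\dd^2$ has finite rank on $\B_1(X)$, so this space has slope decompositions. By Lemma~\ref{exact} and the five lemma, it suffices to treat the injection $S_k(X,K)\to\B_\sph(V)$. On its cokernel, $u$ has norm at most $C|p|^{k/l}$ by Lemma~\ref{truncate}. On the slope $\le\mu$ part, the eigenvalues of $u$ have absolute value at least $|p|^{\mu/2}$, since $\|\dd\|\le1$. So the cokernel has no such part when $k$ is large.
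\end{proof}

\subsection{Galois representations}

For $v|p$, write $\varphi_v=\varphi^{f_v}$ for the linearized crystalline Frobenius. In weight $k\geq4$, let $P_v$ be the monic quartic whose roots are the Weyl conjugates of the Bernstein element $u_v$. Its coefficients are central in the Iwahori--Hecke algebra, and $P_v(u_v)=0$. If $\pi'_v$ has Iwahori invariants, then by (A2) $\rho_{\pi'}$ is semistable at $v$, and $P_v$ specializes to the characteristic polynomial of $\varphi_v$ on $D_\st(\rho_{\pi'}\chi^{2-k})$.

Consider cusp forms on $X$ of weight $k$, with level $K_1(n)$ away from $p$ and Iwahori level at $p$. Choose $e=e(k)$ so that the coefficients of each $p^eP_v$ have norm at most $1$ for all $n$. Let $\T_{k,n}$ be the $\OL$-algebra generated by these coefficients and the spherical operators outside $S\cup Q_n$. It is reduced and finite flat over $\OL$. It carries a continuous pseudocharacter $t_{k,n}$ of $\Gamma_n$, with $t_{k,n}(\Frob_w)=q_w^{-1}T_w$, where $T_w$ is the double coset of $x_1(\varpi_w)$.

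For $\gamma\in\Gamma_n$, choose a place $w=w_n(\gamma)\notin S\cup Q_n$ such that $\gamma$ and $\Frob_w$ have the same images modulo $p^n$ under $\tr r$ and under all $t_{k,n}$ with $4\le k\le n$. We may take $w_n$ locally constant. For $\gamma\in\G$, let $t(\gamma)\in\HH$ be the sequence of operators $q_w^{-1}T_w$ with $w=w_n(\gamma_n)$. Then $\lambda\circ t=\tr r$.

\begin{lemma}\label{family}
After shrinking the disc, the image of $t$ in $\T$ is the trace of an approximable representation $\rho:\G\to\GL_4(\T)$. In $\T$ we have
\begin{equation}\label{relations}
t(\gamma^{-1})=\chi(\gamma)t(\gamma),\qquad t(\tau_i\phi_i^j)-t(\phi_i^j)=\eps a_i(x_{i,1}^j-x_{i,1}^{-j})\quad(j\in\Z).
\end{equation}
\end{lemma}

\begin{proof}
For classical $s$, Lemma~\ref{classical} shows that $\prod_n\T_{k,n}$ acts on $N_s$, and $t(\gamma)$ acts as $(t_{k,n}(\gamma_n))$. So $t$ is a pseudocharacter of dimension $4$ satisfying the first identity.

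For $y\in F_{w_{i,n}}^\times$, the sum of the four Bernstein operators $x_1^{\pm1}(y),x_2^{\pm1}(y)$ is central. It acts on an irreducible representation by the trace of its parameter at $y$. The second identity follows from this and (A2), because the diamond operators $x_1(\zeta_{i,n})$ and $x_2(\zeta_{i,n})$ act on $\B_1$ by $1+\eps a_i$ and $1$.

The set $t(\G)$ is bounded, so its closure becomes compact on a smaller disc. Fix sequences representing a basis of $N$. For $\gamma\in\Gamma_n$, let $t_n(\gamma)$ be a point of this compact set whose matrix best approximates the action of $q_w^{-1}T_w$, $w=w_n(\gamma)$, on the $n$th terms of these sequences. Then $t=\lim t_n$, so $t$ is approximable.

At every point of $\T$ over $s=0$, the pseudocharacter $t$ is the trace of the absolutely irreducible representation $r\otimes E$. The local ring of the disc at $0$ is henselian, so $t$ is the trace of a representation over the corresponding localization of $\T$~\cite{Rou}. Its matrix entries are fixed linear combinations of the functions $t(\gamma\gamma_j)$, where the $r(\gamma_j)$ form a basis of $M_4(E)$. It is therefore defined and approximable over a small disc.
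\end{proof}

For an $E$-linear representation of $G_{F_v}$, let $\D$ denote the component of $D_\cris$ at one fixed embedding into $E$ of the maximal unramified subfield of $F_v$.

\begin{lemma}\label{period}
Let $s$ be classical, and let $B\subset\End(N_s)$ be the commutative $E$-algebra generated by $\T$ and $\prod_n\T_{k,n}$. Put $\rho_B=\rho\otimes_\T B$. For $v|p$, the $B$-module $\D(\rho_B\chi^{2-k})^{\varphi_v=u_v}$ is free of rank one.
\end{lemma}

\begin{proof}
Let $B^\circ$ be the image of $\prod\T_{k,n}$, and let $L=B^\circ[\rho_B(\G)]\subset M_4(B)$. Both are finite over $\OL$, and $L$ spans $M_4(B)$ over $B$. Fix $m$. For almost all $n$, the best approximation procedure of Lemma~\ref{family} gives a ring homomorphism $\T_{k,n}\to B^\circ/p^m$ which respects the coefficients of $p^eP_v$. It extends to a surjection $\T_{k,n}[\Gamma_n]\to L/p^m$ which respects traces and agrees with $\rho_B$ on $G_{F_v}$.

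Let $L_n$ be the image of $\T_{k,n}[\Gamma_n]$ under $\prod_{\pi'}\rho_{\pi'}$. It is a lattice in a semistable representation of $G_{F_v}$. The kernel of the map to $L_n$ pairs to zero with everything under the trace, and the trace form on $L$ is nondegenerate. So this kernel maps into $p^{m-m_0}L$, with $m_0$ independent of $m$ and $n$. After renaming $m$, we obtain surjections $L_n\to L/p^m$, equivariant for $\T_{k,n}$ and $G_{F_v}$. Twist them by $\chi^{2-k}$, so that the weights lie in $[0,2k-3]$.

We use two results of Liu~\cite{Liu}, valid for all $p$. His main theorem says that a lattice is semistable if each of its reductions modulo $p^m$ is a quotient of a semistable lattice with weights in a fixed interval. So $L$ is semistable, and hence so is $\rho_B$. His Theorem~2.4.2 says that two torsion Kisin modules of bounded height, spanning the same \'etale $\varphi$-module, contain one another up to a factor $p^{m_1}$. Here $m_1$ depends only on $F_v$ and the height.

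Let $\M(\cdot)$ be the covariant Kisin module, over a power series ring in $Z$. There is a functorial $\varphi_v$-equivariant isomorphism $(\M/Z)[1/p]\simeq D_\st$~\cite{Kcr}. Let $\mathfrak N$ be the image of $\M(L_n)$ in the \'etale $\varphi$-module of $L/p^m$. The operator $p^eP_v(\varphi_v)$ kills $\M(L_n)/Z$, and hence $\mathfrak N/Z$. Multiplication by $p^{2m_1}$ on $\M(L)/p^m$ factors equivariantly through $\mathfrak N$. Thus $p^{2m_1+e}P_v(\varphi_v)$ kills $\M(L)/(Z,p^m)$ for every $m$. We conclude that $P_v(\varphi_v)=0$ on $D_\st(\rho_B\chi^{2-k})$.

By Lemma~\ref{exact}, each maximal ideal of $B$ comes from a cusp form $\pi'$ of level $K$. The weights of $\rho_{\pi'}\chi^{2-k}$ are $0,k-2,k-1,2k-3$. By weak admissibility, all its Frobenius slopes but the smallest are at least $(k-2)/2$. The slope of $u_v$ is bounded independently of $s$. So $u_v$ is residually a simple root of $P_v$, of smallest slope. The $u_v$-eigenspace in $D_\st(\rho_B\chi^{2-k})$ is therefore a direct summand, free of rank one, and the monodromy operator kills it.
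\end{proof}

\subsection{The cocycle}

Let $M\subset N_0$ be the $\lambda_\eps$-eigenspace of $\HH$. Apply Lemma~\ref{eigen} with a cover containing $V$. Restrict to $V$, average over $K_S$, and project to slope $\le\mu$. This shows that $\pr(M)$ contains the vectors of $\pi_S^{K_S}$ which are Iwahori-invariant at $p$. In particular $E[\eps]$ acts faithfully on $M$.

It follows that $\lambda_\eps\circ t$ is an approximable pseudocharacter. It is the trace of a deformation $r_\eps=(1+\eps c)r$, for an approximable cocycle $c$. By the first identity of \eqref{relations}, $c$ is cohomologous to its projection to $\g_E$, and we replace it by this projection. The second identity gives
$$\tr\bigl(c(\tau_i)r(\sigma_i)^j\bigr)=a_i(\alpha_i^j-\alpha_i^{-j})\qquad\text{for all }j.$$
The tame relation, and the congruence on the norm of $w_{i,n}$, show that $c(\tau_i)$ commutes with $r(\sigma_i)$. Hence $c(\tau_i)=a_i\xi_i$. This proves part (1) of Theorem~\ref{classes}.

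By (A3), part (2) reduces to showing that $r_\eps$ is de Rham at each $v|p$. Let $\kappa$ be the toric rank of $A$ at $v$, so that $\dim\D(r)=4-\kappa$.

\begin{lemma}\label{minpoly}
The minimal polynomial of $u_v$ on the Iwahori invariants of $\pi_v$ has degree at least $4-\kappa$.
\end{lemma}

\begin{proof}
Write $q=q_v$. Up to a scalar, $u_v$ is the Bernstein element $x_1$. Suppose that a simple reflection $\varsigma$ pairs to $1$ with a cocharacter $x$, so that $T_\varsigma\,\varsigma(x)\,T_\varsigma=qx$. Then $x$ is not a scalar $z$ on a nonzero generalized weight space fixed by $\varsigma$. Otherwise $\varsigma(x)=qzT_\varsigma^{-2}$ would have its eigenvalues among $zq^{\pm1}$, whereas they equal $z$. We now use the classification of the generic tempered representations $\pi_v$, in the notation of~\cite{RS}.

If $\kappa=0$, then $\pi_v$ is an irreducible unramified principal series. Its Iwahori invariants have dimension $8$ and are generated over $E[x_1^{\pm1},x_2^{\pm1}]$ by the spherical vector. They are thus a fibre of this ring over its Weyl invariants. The elements $1,x_1,x_1^2,x_1^3$ are independent in every such fibre.

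If $\kappa=1$, then $\pi_v$ has type IIa. The weights of $(x_1,x_2)$ are $(q^{-1/2},\psi^{\pm1})$ and $(\psi^{\pm1},q^{-1/2})$, with $\psi$ of complex absolute value $1$. If $\psi^2\ne1$, then $x_1$ has three eigenvalues. If $\psi^2=1$, then $x_2$ is not scalar on the generalized weight space $(q^{-1/2},\psi)$. The intertwining operator exchanging $x_1$ and $x_2$ is invertible there, so $x_1$ is not scalar on the generalized weight space $(\psi,q^{-1/2})$.

If $\kappa=2$, then $\pi_v$ has type VIa and contains the weight $(q^{-1/2},q^{-1/2})$, on which $x_1$ is not scalar.
\end{proof}

Consider the $(\varphi,\Gamma)$-module of $\rho\otimes(\chi^{-b})^s|_{G_{F_v}}$ over $\T$, twisted by the rank one module with trivial $\Gamma$-action and $\varphi_v=u_v^{-1}$. Its cohomology is computed by a perfect complex in degrees $[0,2]$, compatibly with base change~\cite[\S4.4]{KPX}. Dualizing the first differential gives a finite $\T$-module $\mathcal H$ with
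$$\Hom_\T(\mathcal H,B)=\D(\rho_B\chi^{-bs})^{\varphi_v=u_v}$$
for every finite-dimensional $\T$-algebra $B$ lying over $s=0$ or a classical $s$. No condition on the filtration appears, since the weights are nonnegative. By Lemma~\ref{period}, the Fitting ideal of $\mathcal H$ kills $N_s$ for all classical $s$. It is therefore zero.

Let $B_0$ be the image of $\T$ in $\End(M)$, so that $\rho_{B_0}\simeq r_\eps\otimes_{E[\eps]}B_0$. Put $D^*=\Hom_{E[\eps]}(\D(r_\eps),E[\eps])$. Let a variable $U$ act on $D^*$ by $\varphi_v$ and on $B_0$ by $u_v$. Since $E[\eps]$ is self-injective and $\D$ is left exact, we have $\D(r_\eps\otimes M')=\Hom_{E[\eps]}(D^*,M')$ for every finite $E[\eps]$-module $M'$. Comparing the functors which they represent gives
$$\mathcal H\otimes_\T B_0\simeq D^*\otimes_{E[\eps][U]}B_0.$$
So the Fitting ideal of $D^*$ over $E[\eps][U]$ kills $M$.

The module $D^*$ has a minimal set of $4-\kappa$ generators over $E[\eps]$. If it is not free, we may suppose that $\eps$ kills the first of them. Take this relation together with the relations expressing the action of $U$ on the remaining generators. Their determinant is $\eps P(U)$, with $P$ monic of degree $3-\kappa$. Then $P(u_v)$ kills $\pr(M)$, contradicting Lemma~\ref{minpoly}. Hence $D^*$ is free, and $D_\cris(r_\eps)\to D_\cris(r)$ is surjective.

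The image of $c$ in $H^1(F_v,\g_E\otimes B_\dR^+)$ has the form $\Theta\cdot\log\chi$ with $\Theta\in\Fil^0D_\dR(\g_E)$~\cite[II.1.2.3]{Kato}. The endomorphism $\Theta$ of $D_\dR(r)$ is the obstruction to lifting de Rham periods to $r_\eps$. So it kills the subspace $D'$ spanned by $D_\cris(r)$. Being skew, it has image in $D'^\perp$. By the uniformization of $A$, the subspace $D'^\perp$ comes from the unramified subrepresentation of rank $\kappa$ attached to the toric part. Hence
$$D'^\perp\cap\Fil^1=0,\qquad D'+\Fil^1=D_\dR(r).$$
Since $\Theta$ preserves $\Fil^1$, it kills $\Fil^1$ as well as $D'$. Thus $\Theta=0$ and $r_\eps$ is de Rham. This proves part (2).

\subsection{Integrality}

It remains to prove part (3). Spread out $X_{K^\circ}$ and the moduli cover of $Y_{K^\circ}$ over a localization of $\Z$. For large $p$ we obtain a smooth model $\mathfrak Y$ of $Y_{K^\circ}$ over $\OL$, whose prime-to-$p$ covers are finite \'etale and carry the Hecke action on $\omega^2$. Let $\mathcal M=H^0(\mathfrak Y,\omega^2)$. For large $p$, the special fibre of $X_{K^\circ}$ is normal, its boundary has codimension at least two, and $H^0$ commutes with base change. Hence
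\begin{equation}\label{lift}
H^0(\mathfrak Y,\omega^2\otimes E/\OL)=\mathcal M\otimes E/\OL.
\end{equation}
Fix, over a number field and independently of $p$, a form $f\in\pi^{K^\circ}$ and a linear functional $\ell_0$ on modular forms of level $K^\circ$, such that $\ell_0(f)=1$ and $\ell_0$ has the Hecke eigenvalues of $\pi$. For large $p$, both are integral.

The $W$-conjugates of $\lambda|_R$ are distinct modulo $\varpi$. So there is a Laurent polynomial $P\in R$, with coefficients in $\OL$, which is $1$ at $\lambda$ and $0$ at the other conjugates. The vector of the $\lambda$-eigenspace corresponding to $f$ is $Pf$. It is represented by integral forms of level $K_0(n)$, and $\e Pf=f$.

Let $T=(T_n)$ be a sequence of integral spherical operators. By Lemma~\ref{eigen}, there is a $K^\circ_S$-invariant class $Pf+\eps g\in\check H^0(\B_1)$, at some deeper level $K_S$, with
$$(T-\lambda(T))g=\lambda'(T)Pf.$$
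Here we have removed the localization by applying a power of $\dd/\lambda(\dd)$.

Restrict the \v Cech cover to the preimage of the generic fibre of an affine open in the formal completion of $\mathfrak Y$. The complex of integral sections at level $K_1(n)$ is a finite \'etale base change of one fixed complex, whose cohomology in positive degrees is killed by a power of $p$. So $g_n$ is approximated there by actual sections, with error tending to zero. After averaging, these have level $K^\circ$ at $S$. For almost all $n$ they glue to a section of $\omega^2\otimes E/\OL$ on the cover of $\mathfrak Y$ with level $K_1(n)$ at $Q_n$. This section is killed by a power of $p$ independent of $n$.

The section is $K_0(n)$-invariant, because $a$ and $Pf$ are integral. Let $g_n'$ be its trace from $K_0(n)$ to $K^\circ$, which lies in $\mathcal M\otimes E/\OL$ by \eqref{lift}. For almost all $n$,
$$(T_n-\lambda(T))g'_n=\lambda'(T)f\quad\text{in }\mathcal M\otimes E/\OL.$$
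Apply $\ell_0$. The eigenvalues of $T_n$ on $\pi$ tend to $\lambda(T)$, so the left side gives $0$ for almost all $n$. Hence $\lambda'(T)\in\OL$.

Thus $\lambda_\eps\circ t$ takes values in $\OL[\eps]$. As $\bar r$ is absolutely irreducible, $r_\eps$ may be chosen over $\OL[\eps]$. As $p$ is odd, the projection of $c$ to $\g_E$ lies in $\g$. This completes the proof of Theorem~\ref{classes}. \qed

\section{Proofs}

Fix a generator of $\Z_p(1)$. A Taylor--Wiles pair defines a functional $\ell(y)=\tr(\xi\,y(\sigma))$ on $H^1(G_{F,S},\g_E(1))$. If $\bar r(\sigma)$ has distinct eigenvalues, the same formula defines a functional on $H^1(G_{F,S},\bar\g(1))$, where $\bar\g=\g/\varpi$. Lemma~\ref{detect} below shows that these functionals separate classes.

\begin{proof}[Proof of Theorem~\ref{second}]
Make a solvable totally real base change so that $A$ is semistable with split toric part above $p$. By requiring finitely many auxiliary places to split, we can keep the image of $r$ unchanged. Modularity is preserved, and restriction is injective on $H^1_f(F,\g_E)$. An enormous group acts absolutely irreducibly, so \S4 applies.

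Suppose that $H^1_f(F,\g_E)\ne0$. By \eqref{GW} and Lemma~\ref{detect}, there are $d+1$ pairs whose functionals $\ell_i$ are linearly independent on $H^1_f(F,\g_E(1))$. Take $a$ and $c=\lim c_n$ from Theorem~\ref{classes}, and let $y\in H^1_f(F,\g_E(1))$. Scale $(a,c)$ and $y$ so that the cocycles are integral.

For each $m$ and almost all $n$, the reduction of $c_n$ modulo $p^m$ is a continuous cocycle on $\Gamma_n$, which agrees with $c$ on $G_{F_v}$ for $v\in S$. The local invariants of $c_n\cup y$ sum to zero. Those at $S$ vanish, since the local groups $H^1_f$ are orthogonal. Those at infinity are killed by $2$. The invariant at $w_{i,n}$ is $\tr(c_n(\tau_{i,n})y(\phi_{i,n}))$, up to a unit independent of $y$. Passing to the limit gives units $\upsilon_i\in\Z_p^\times$ with
\begin{equation}\label{recip}
\sum_i\upsilon_ia_i\ell_i(y)=0\qquad\text{for all }y.
\end{equation}
Since $a\neq0$, this contradicts the independence of the $\ell_i$.
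\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Restriction of Selmer groups to a finite extension has finite kernel, and is injective when $p$ does not divide the degree. So we may replace $F$ by a fixed totally real extension. First make $A$ semistable everywhere with split toric parts. Then make it modular, by the potential modularity theorem of~\cite[\S9]{BCGP}. By Serre~\cite{Serre}, the image of $r_p$ is open in $\GSp_4(\Q_p)$ for every $p$, and equals $\GSp_4(\Z_p)$ for large $p$. An open subgroup of $\Sp_4(\Q_p)$ is enormous. So Theorem~\ref{second} gives $H^1_f(F,\g_E)=0$, which is equivalent to (1).

For (2), let $p$ be large. Let $\mathcal L_v\subset H^1(F_v,\bar\g)$ be the image of $H^1_f(F_v,\g)$, the preimage of $H^1_f(F_v,\g_E)$. Then $H^1_{\mathcal L}(F,\bar\g)$ surjects onto $H^1_f(F,\g_E/\g)[\varpi]$. At finite places,
$$\dim\mathcal L_v-\dim H^0(F_v,\bar\g)=\dim H^1_f(F_v,\g_E)-\dim H^0(F_v,\g_E).$$
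As in \eqref{GW}, it follows that
$$\dim H^1_{\mathcal L^\perp}(F,\bar\g(1))=d+\dim H^1_{\mathcal L}(F,\bar\g).$$
If the last term is nonzero, Lemma~\ref{detect} provides $d+1$ pairs, with residually distinct eigenvalues, whose functionals are independent on $H^1_{\mathcal L^\perp}(F,\bar\g(1))$. By Theorem~\ref{classes}(3), $c$ is integral while $a$ is nonzero modulo $\varpi$. The reduction of $c$ lies in $\mathcal L_v$ for $v\in S$. So \eqref{recip} holds modulo $\varpi$ on this space, a contradiction.
\end{proof}

It remains to prove the lemma used in both arguments.

\begin{lemma}\label{detect}
If $r(G_{F(\zeta_{p^\infty})})$ is enormous, every nonzero $y\in H^1(G_{F,S},\g_E(1))$ satisfies $\ell(y)\ne0$ for some Taylor--Wiles pair. If $p\ge7$ and $r(G_F)=\GSp_4(\Z_p)$, the same holds for $H^1(G_{F,S},\bar\g(1))$, using pairs with residually distinct eigenvalues.
\end{lemma}

\begin{proof}
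By Bogomolov's theorem, the image of $r$ contains a scalar of infinite order. In the second case it contains the scalar $2$. This central element acts on the coefficients by a scalar other than $1$, so the cohomology of $r(G_F)$ vanishes. Hence $y(\gamma)\ne0$ for some $\gamma\in\ker r$.

The elements $\xi$ attached to Taylor--Wiles pairs span $\g_E$, because they are twice the projections to $\g_E$ of eigenprojectors which span $M_4(E)$. In the second case they span $\bar\g$, because $\bar\g$ is absolutely irreducible. So $\tr(\xi\,y(\gamma))\ne0$ for some pair $(\sigma,\alpha)$. Since $y(\gamma\sigma)=y(\gamma)+y(\sigma)$, one of the pairs $(\sigma,\alpha)$ and $(\gamma\sigma,\alpha)$ has $\ell(y)\neq0$.
\end{proof}

\end{document}
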